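\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{ex}[thm]{Example}
\newtheorem*{out}{Outline}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\PP}{\mathsf P}
\newcommand{\EE}{\mathsf E}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}
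\newcommand{\bL}{\mathbf L}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\Si}{\Sigma^\infty}
\newcommand{\Oi}{\Omega^\infty}

\begin{document}
\title{Poincar\'e embeddings and the cyclic Lie tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a convergent tower for the space of codimension zero Poincar\'e
embeddings of $P$ in $N$, assuming only that $P$ has homotopy codimension at
least three. Its first stage is the space of Poincar\'e immersions. Its $j$-th
layer is a twisted cohomology theory of $P^{\times j}$, built from a wedge of
$(j-2)!$ spheres that realizes the cyclic Lie representation. It converges at
the same rate as the tower for smooth embeddings. Klein had found a tower when
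$N$ is a disk, $P$ is sectioned and the embeddings are unlinked; we remove all
three restrictions. As an application, we improve the Goodwillie--Klein
disjunction estimate for interior Poincar\'e embeddings to the value they expected.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $P$ and $N$ be compact smooth $n$-manifolds, with $P$ built from handles of
index at most $k\le n-3$. Manifold calculus approximates the space of smooth
embeddings of $P$ in $N$ by a tower that begins with the space of immersions.
The map to the $j$-th stage is $(3-n+(j+1)(n-k-2))$-connected
\cite{We}, \cite{GW}, \cite{GK2}. The tower is made by restricting embeddings to
finite unions of balls, and this construction is not available for Poincar\'e
spaces. Klein therefore asked the following.

\begin{ques}[{\cite[ques.~1.2]{K4}}]\label{ques}
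Do spaces of Poincar\'e embeddings admit a tower like that of Goodwillie and Weiss?
\end{ques}

He gave an answer in \cite[thm.~C]{K4} under three restrictions. The target is
the disk $D^n$. The source is \emph{sectioned}, meaning that $\partial P\to P$
comes with a homotopy section. Finally, the embedding space is replaced by a
space $\mathfrak LE(P,D^n)$ of \emph{unlinked} embeddings, which carry a null
homotopy of the resulting map from $P$ to the complement. He shows that
$\mathfrak LE(P,D^n)$ is a union of components of $\Omega^{n-1}P^\xi$, where
$P^\xi$ is the cofiber of the section, and then applies the Goodwillie tower of
the identity to $P^\xi$.

Without these restrictions, the obstruction theories known to us are confined to
the metastable range \cite{K2}, \cite{K5}. Beyond that range there are the
connectivity estimates of Goodwillie and Klein \cite{GK1}, which do not describe
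any layers. Other links between embeddings and the Goodwillie tower of the
identity appear in \cite{Ma1}, \cite{Ko} and \cite{Jin}; these concern embeddings
of manifolds.

We answer Question \ref{ques} for the full embedding space, with arbitrary target
and no sectioning.

\subsection{Poincar\'e embeddings and immersions}
Let $P$ and $N$ be homotopy finite Poincar\'e spaces of dimension $n$. They may
have boundary and need not be connected or orientable. We say that $P$ has
\emph{homotopy codimension} $\ge r$ if $\partial P\to P$ is $(r-1)$-connected.
Throughout, $P$ has homotopy codimension $\ge 3$.

A \emph{Poincar\'e embedding} of $P$ in $N$ is an $n$-dimensional Poincar\'e
space $C$ with boundary $\partial P\amalg\partial N$, together with an
equivalence $P\cup_{\partial P}C\simeq N$ under $\partial N$. These form a space
$E(P,N)$ \cite[defn.~2.8]{GK1}, which maps to the function space $\map(P,N)$. As
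in \cite{K4}, the space of \emph{Poincar\'e immersions} is
\[
I(P,N)=\colim_i E(P\times D^i,N\times D^i).
\]
For a space over $\map(P,N)$, a subscript $f$ denotes its homotopy fiber at
$f\colon P\to N$.

\subsection{The coefficient spectra}
Let $\cW_j$ be the $j$-th coefficient spectrum of the identity functor of based
spaces. It has a $\Sigma_j$-action, and its underlying spectrum is a wedge of
$(j-1)!$ copies of $S^{1-j}$ \cite{Jo}. Let $\Lie(j)$ be the multilinear part of
the free Lie ring on $x_1,\dots,x_j$. The \emph{cyclic Lie representation}
$\Lie((j))$ is the kernel of the surjection
\begin{equation}\label{eq:bracket}
\Ind_{\Sigma_{j-1}}^{\Sigma_j}\Lie(j-1)\to\Lie(j),\qquad
x_i\otimes v\mapsto[x_i,v]
\end{equation}
(cf.\ \cite{GeK}, \cite{RW}). In \S\ref{sec:coeff} we construct an equivariant map
\[
\beta_j\colon \Ind_{\Sigma_{j-1}}^{\Sigma_j}\cW_{j-1}\to\Sigma\cW_j,\qquad j\ge2 .
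\]
Let $\cC_j$ be its homotopy fiber.

\begin{prop}\label{prop:cyclic}
The underlying spectrum of $\cC_j$ is a wedge of $(j-2)!$ copies of $S^{2-j}$, and
$\pi_{2-j}\cC_j\cong\Lie((j))\otimes\sgn$ as a $\Sigma_j$-module.
\end{prop}

\subsection{The tower; the first main result}
Let $\nu_P$ be the Spivak fibration of $P$, regarded as a parametrized spectrum
with fiber $S^{-n}$. Put $\tau_P=\Sigma^{-1}\nu_P^{-1}$, which has fiber
$S^{n-1}$. Define $\tau_N$ in the same way. Given $f\colon P\to N$, let $\cT_j$
be the spectrum over $P^{\times j}$ whose fiber at $(x_1,\dots,x_j)$ is the Thom
spectrum
\[
\colim_{(y,\gamma_1,\dots,\gamma_j)}\
\tau_{N,y}^{-1}\wedge\tau_{P,x_1}\wedge\dots\wedge\tau_{P,x_j}.
\]
Here $y\in N$ and $\gamma_i$ is a path from $f(x_i)$ to $y$. When $N$ is
connected, this is the Thom spectrum of a stable spherical fibration of rank
$(j-1)(n-1)$ over $(\Omega N)^{\times(j-1)}$. Writing $\Gamma$ for the spectrum
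of sections, set
\[
\Lambda_j(f)=\Gamma(P^{\times j};\cC_j\wedge\cT_j)_{h\Sigma_j}.
\]

\begin{bigthm}\label{thm:A}
Let $P$ and $N$ be $n$-dimensional Poincar\'e spaces, and let $P$ have homotopy
codimension $\ge n-k\ge3$. There is a tower
\[
\cdots\to E_j(P,N)\to E_{j-1}(P,N)\to\cdots\to E_1(P,N)
\]
of spaces over $\map(P,N)$, with compatible maps
$\phi_j\colon E(P,N)\to E_j(P,N)$, that has the following properties.
\begin{itemize}
\item The map $\phi_j$ is $(3-n+(j+1)(n-k-2))$-connected. Hence
$E(P,N)\simeq\lim_jE_j(P,N)$.
\item The space $E_1(P,N)$ is equivalent to $I(P,N)$, and to the space of pairs
consisting of a map $f\colon P\to N$ and an equivalence $\nu_P\simeq f^*\nu_N$.
\item For $j\ge2$ and each $f$ there is a homotopy fiber sequence
\[
E_j(P,N)_f\to E_{j-1}(P,N)_f\xrightarrow{\ \ell\ }\Oi\Sigma\Lambda_j(f).
\]
Thus a point $x$ over $f$ lifts to $E_j(P,N)$ if and only if its class
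$\ell(x)\in\pi_{-1}\Lambda_j(f)$ vanishes. In that case the space of lifts is
equivalent to $\Oi\Lambda_j(f)$.
\end{itemize}
\end{bigthm}

\begin{rems}
(1). No embedding is assumed to exist. If $(j+1)(n-k-2)\ge n-3$, then $P$ embeds
in $N$ if and only if $E_j(P,N)$ is non-empty.

(2). Let $N=D^n$, and let $V_j$ be the reduced standard representation of
$\Sigma_j$. An immersion trivializes $\nu_P$, and we obtain
\begin{equation}\label{eq:disk}
\Lambda_j\simeq F_*(P^{\times j}_+,\cC_j\wedge S^{(n-1)V_j})_{h\Sigma_j},
\end{equation}
where $F_*$ is the function spectrum. This is the formula of \cite[thm.~C]{K4}
with $\cC_j$ in place of $\cW_j$. The estimate for $\phi_j$ is one better than
the estimate given there for unlinked embeddings, and it equals the smooth one.

(3). The path components of $I(P,N)$ were studied in \cite{K1}, and its homotopy
type for $N=D^n$ in \cite{K4}.

(4). Brackets on the Goodwillie tower of the identity have been studied in
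\cite{Be}, \cite{Ko} and \cite{Ma2}. We expect $\beta_j$ to be the bracket of the
spectral Lie operad, and $\cC_j$ to be a shifted dual of the tree space of
\cite{RW}. We neither prove nor use these statements. Nor do we address the
conjecture of \cite{K4} on the comparison with the smooth tower.
\end{rems}

\begin{ex}[One disk]
For $n\ge3$ the space $E(D^n,D^n)$ is the monoid $G_n$ of self-equivalences of
$S^{n-1}$. Theorem \ref{thm:A} factors the stabilization $G_n\to G$ into principal
fibrations with fibers $\Oi(\cC_j\wedge S^{(n-1)V_j})_{h\Sigma_j}$. The module
$\Lie((3))$ is the sign representation. So the third layer begins in degree
$2n-3$, with $\mathbb Z$ if $n$ is odd and $\mathbb Z/2$ if $n$ is even. This
agrees with Haefliger's group of knots $S^{2n-3}\subset S^{3n-3}$ \cite{Hae}.
\end{ex}

\begin{ex}[Several disks]
Let $T$ be a finite set, let $n\ge4$, and take $P=D^n\times T$ and $N=D^n$. The
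homotopy groups of $I(P,D^n)\simeq G^T$ are finite. Rationally, $\Lambda_j$ is
concentrated in degree $(j-1)(n-2)+1$, and no two of these degrees are adjacent.
Hence for $j\ge2$
\[
\pi_{(j-1)(n-2)+1}E(P,D^n)\otimes\mathbb Q\cong
\big(\Lie((j))\otimes\sgn^{\otimes n}\otimes(\mathbb Q^T)^{\otimes j}\big)_{\Sigma_j},
\]
and the other higher rational homotopy groups vanish. These groups are bounded in
\cite{K4}; the answer has the form familiar from derivation models \cite{BM}.
Taking $|T|=j+1$ shows that the estimate for $\phi_j$ is sharp for every $j$.
\end{ex}

\subsection{Unlinked embeddings; the second main result}
For sectioned $P$, let $\mathfrak LE_j(P,D^n)$ be the $j$-th stage of Klein's
tower. It consists of the components of $\Omega^{n-1}\PP_j(\mathrm{id})(P^\xi)$
that lie over stable normal invariants, where $\PP_j$ denotes $j$-excisive
approximation.

\begin{bigthm}\label{thm:B}
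If $P$ is sectioned, then the forgetful map $\mathfrak LE(P,D^n)\to E(P,D^n)$
extends to a map of towers $\mathfrak LE_j(P,D^n)\to E_j(P,D^n)$. This is an
equivalence for $j=1$. For $j\ge2$, the map of layers is induced by the connecting
map $\cW_j\to\cC_j$.
\end{bigthm}

\subsection{Multiple disjunction; the third main result}
Let $Q_1,\dots,Q_s$ be $n$-dimensional Poincar\'e spaces, with $s\ge2$. For
$S\subset\{1,\dots,s\}$ write $Q_S=\coprod_{i\in S}Q_i$.

\begin{bigthm}\label{thm:C}
If $Q_i$ has homotopy codimension $\ge n-q_i\ge3$ for each $i$, then the cube
$S\mapsto E(Q_S,N)$ is $(3-n+\sum_i(n-q_i-2))$-cartesian.
\end{bigthm}

The main theorem of \cite{GK1} gives this with $2-n$ in place of $3-n$, and its
authors write that they expect the stronger estimate. Their theorem also allows the
$Q_i$ to meet $\partial N$. We treat only interior embeddings.

\begin{out}
The method is to keep $P$ and $N$ fixed and to treat $\partial P$ as a variable.
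This makes the embedding space part of the value of an analytic functor
(\S\ref{sec:emb}). The $j$-th Taylor layer of this functor mixes a cohomology
theory of $P^{\times j}$ with one of $P^{\times(j+1)}$. In \S\ref{sec:pair} we cut
each layer in two and regroup, and we show that the pieces so brought together are
attached by a bilinear pairing. In \S\ref{sec:coeff} we identify the universal such
pairing with the Whitehead product on its lowest homotopy group. Theorem
\ref{thm:A} is proved in \S\ref{sec:A}, and Theorems \ref{thm:B} and \ref{thm:C} in
\S\ref{sec:BC}. Conventions are collected in \S\ref{sec:prelim}.
\end{out}

\section{Preliminaries}\label{sec:prelim}

\subsection{Spaces and spectra}
We work in the $\infty$-categories of spaces and spectra, so all limits, colimits
and fibers are the homotopy invariant ones. \emph{Finite} means homotopy finite. A
map is $r$-connected if its fibers are $(r-1)$-connected. A spectrum is
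$r$-connective if its homotopy groups vanish below degree $r$. For a map of spaces
$F\to F'$ we write $F'/F=F'\cup_F*$. A \emph{fiber sequence} $F\to F'\to\Oi\bB$
identifies $F$ with the fiber over $0$, which may be empty.

\subsection{Parametrized spectra}
A spectrum over $B$ is a functor from $B$ to spectra. Pullback along a map $f$ has
a left adjoint $f_!$, and $f_!(\cE'\wedge f^*\cE)\simeq f_!\cE'\wedge\cE$. We often
omit pullbacks from the notation. For a map $W\to B$, let $S_{B,W}$ be the spectrum
over $B$ with fibers $\cof(\Si_+W_b\to S^0)$. It is $(m+1)$-connective if $W\to B$
is $m$-connected. Put $\Gamma(B;\cE)=\lim_B\cE$ and
\[
\Gamma(B,W;\cE)=\fib(\Gamma(B;\cE)\to\Gamma(W;\cE)),\qquad
H(B,W;\cE)=\colim_B S_{B,W}\wedge\cE .
\]
Then $\Gamma(B,W;\cE)$ is the spectrum of maps $S_{B,W}\to\cE$. If $B$ and $W$ are
finite, then $\Gamma(B,W;-)$ commutes with colimits.

A Poincar\'e space $N$ has a class $[N]\in\pi_0H(N,\partial N;\nu_N)$, and cap
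product with it gives equivalences
\begin{equation}\label{eq:duality}
\Gamma(N;\cE)\simeq H(N,\partial N;\nu_N\wedge\cE),\qquad
\Gamma(N,\partial N;\cE)\simeq H(N;\nu_N\wedge\cE)
\end{equation}
(see \cite{Sp}, \cite{K3}). In particular, $\Gamma(N,\partial N;-)$ lowers
connectivity by at most $n$.

Let $F\to F'\xrightarrow{\kappa}\Oi\bB$ be a fiber sequence. For $y\in F'$, the
point $\kappa(y)$ and its null homotopy over $F_y$ define a map
$\theta_y\colon(S_{F',F})_y\to\bB$. The colimit over $y$ is the \emph{Thom map}
\[
\theta\colon\Si(F'/F)\to F'_+\wedge\bB .
\]
Its composite with the projection to $\bB$ is the adjoint $\bar\kappa$ of $\kappa$.

\begin{lem}\label{lem:thom}
If $\bB$ is $r$-connective with $r\ge2$, then $\fib(\theta_y)$ is
$(2r-1)$-connective.
\end{lem}

\begin{proof}
A path from $\kappa(y)$ to $0$ identifies $\theta_y$ with the suspension of the
counit $\Si\Oi\Sigma^{-1}\bB\to\Sigma^{-1}\bB$. Apply the Freudenthal theorem.
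\end{proof}

\subsection{Functor calculus}
Let $\cA$ be the category of finite spaces over $P$, and let $\cA_*$ be the category
of finite spaces over $P$ with a section. The functors below have domain $\cA$,
$\cA_*$, or the category of based spaces. An object $A$ has \emph{level} $m$ if its
map to the terminal object is $m$-connected.

For a finite set $U$, let $A*U$ be the fiberwise join. The cube $U\mapsto A*U$ is
strongly cocartesian, and joining with a non-empty set raises the level by one.
Recall that
\[
T_iF(A)=\lim_{\emptyset\ne U\subset\{0,\dots,i\}}F(A*U),\qquad
\PP_iF=\colim_lT_i^lF .
\]
The operation $\PP_i$ commutes with finite limits, with $\Oi$, and with
precomposition by functors that preserve pushouts and the terminal object.

A natural transformation has \emph{order} $r$ if there is a constant $c$ such that,
for all large $m$, it is $(rm-c)$-connected on objects of level $m$. A functor $F$
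has order $r$ if $F\to*$ does. We use the following facts from \cite{G2}, \cite{G3}
and \cite[\S6.1]{Lu}.
\begin{itemize}
\item[(F1)] If $u$ has order $r\ge i$, then so does $\PP_iu$. If $r>i$, then
$\PP_iu$ is an equivalence on every object. (Each application of $T_i$ improves the
estimate by $r-i$.)
\item[(F2)] Restriction from $\cA$ to $\cA_*$ is an equivalence on categories of
$j$-homogeneous spectrum-valued functors. On a pointed domain, $\Oi$ is an
equivalence from spectrum-valued to space-valued $j$-homogeneous functors.
\item[(F3)] The assignment $\mathcal V\mapsto(\mathcal V\wedge(\Si-)^{\wedge j})_{h\Sigma_j}$
is an equivalence from spectra with $\Sigma_j$-action to the $j$-homogeneous functors
from based spaces to spectra that preserve filtered colimits.
\item[(F4)] The smash product of an $i$-excisive and a $j$-excisive spectrum-valued
functor is $(i+j)$-excisive.
\end{itemize}

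\begin{defn}
A space-valued functor $F$ is \emph{tame} if $F(*)\simeq*$ and $F\to\PP_iF$ has order
$i+1$ for every $i\ge0$. For $j\ge1$ we then put
\[
\bD_jF=\Sigma^{-1}\PP_j\Si(\PP_{j-1}F/F).
\]
\end{defn}

The next lemma is Goodwillie's delooping \cite[lem.~2.2]{G3}, in a form that needs no
basepoints.

\begin{lem}\label{lem:deloop}
If $F$ is tame, then $\bD_jF$ is $j$-homogeneous and has order $j$. There is a fiber
sequence
\[
\PP_jF\to\PP_{j-1}F\to\Oi\Sigma\bD_jF,
\]
natural in $F$.
\end{lem}

\begin{proof}
Put $R=\PP_{j-1}F/F$. It has order $j$, so (F1) gives the first assertion. The maps
$F\to\PP_{j-1}F$ and $F\to*$ have orders $j$ and $1$. By the Blakers--Massey theorem,
$F\to\fib(\PP_{j-1}F\to R)$ has order $j+1$. The map $R\to\Oi\Si R$ has order
$2j\ge j+1$. Now apply $\PP_j$ and use (F1).
\end{proof}

On a pointed domain, $\Oi\bD_jF$ is therefore the usual $j$-th layer. By (F2), $\bD_j$
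preserves finite limits. The identity functor of based spaces is tame, and its layers
are $U\mapsto\bL_j(\Si U)$, where
\[
\bL_j(X)=(\cW_j\wedge X^{\wedge j})_{h\Sigma_j}.
\]

\section{Poincar\'e embeddings}\label{sec:emb}

Fix a map $f\colon P\to N$.

\subsection{The moduli functors}
Let $A\in\cA$, and let $W$ be a finite space over $N$. Define $M_W(A)$ to be the space
of finite spaces $C$ over $N$, equipped with maps $A\to C$ and $W\to C$ over $N$, such
that the induced map
\[
P\cup_AC\to N
\]
is an equivalence. This is contravariant in $W$. It is covariant in $A$ by means of
$C\mapsto A'\cup_AC$. We have $M_W(P)\simeq*$. The fiber of
$M_W(A)\to M_\emptyset(A)$ at $C$ is the space $\map_N(W,C)$ of maps over $N$. Spaces
closely related to $M_\emptyset$ were studied in \cite{GK1} and, for contractible $N$,
in \cite{KP}.

Suppose that $A$ has level $2$. Then $C\to N$ is $2$-connected, so every local system
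on $C$ comes from $N$. The pairs $(C,A)$ and $(N,P)$ have the same twisted chains. By
Wall's theorems \cite{Wa}, the finiteness of $C$ is then automatic, and $(C,A)$ has
homotopy dimension $\le d$ for some $d\ge3$ that depends only on $f$.

Let $\mathcal U_d(A)$ be the classifying space of spaces under $A$ of relative homotopy
dimension $\le d$. We need the analyticity of pushforward \cite[\S1, \S6]{GK1} (for
$r=1$ see \cite[ex.~2.4]{GK1}).

\begin{thm}[Goodwillie--Klein]\label{thm:GK}
Let $d\ge2$. If $A_\bullet$ is a strongly cocartesian $r$-cube whose initial maps are
$k_i$-connected, with $k_i\ge2$, then $\mathcal U_d(A_\bullet)$ is
$(2-d+\sum_i(k_i-1))$-cartesian.
\end{thm}

\begin{prop}\label{prop:analytic}
There is a constant $c$, depending only on $f$ and $W$, such that
$M_W(A)\to\PP_iM_W(A)$ is $((i+1)(m-1)-c)$-connected whenever $i\ge0$ and $A$ has level
$m\ge2$. In particular, $M_W$ is tame.
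\end{prop}

\begin{proof}
Consider the $(i+1)$-cube $U\mapsto A*U$. All its vertices have level $2$, so
$M_\emptyset(A*U)$ is the fiber of $\mathcal U_d(A*U)\to\mathcal U_d(P)$ at $N$. By
Theorem \ref{thm:GK}, the cube $M_\emptyset(A*U)$ is $(2-d+(i+1)(m-1))$-cartesian.

For $C\in M_\emptyset(A)$, the cube $C\cup_A(A*U)$ is $(1+(i+1)(m-1))$-cartesian by the
higher Blakers--Massey theorem \cite[thm.~2.3]{G2}. Applying $\map_N(W,-)$ lowers this
by at most $\dim W$. The resulting cubes are the fibers of the map from $M_W(A*U)$ to
$M_\emptyset(A*U)$. Hence $M_W\to T_iM_W$ satisfies the stated estimate. Each
application of $T_i$ improves that estimate by one, so it also holds for
$M_W\to\PP_iM_W$.
\end{proof}

\subsection{Normal invariants}
Define linear functors of $A\in\cA$ by
\[
\be=\Sigma^{-1}S_{P,A},\qquad \bc=f_!\be .
\]
Their values are spectra over $P$ and over $N$ respectively. For $C\in M_W(A)$, the
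equivalence $P\cup_AC\simeq N$ gives $S_{N,C}\simeq f_!S_{P,A}$. The map
$S_{N,W}\to S_{N,C}$ therefore defines the \emph{collapse}
\begin{equation}\label{eq:collapse}
M_W(A)\to\Oi\Sigma\Gamma(N,W;\bc).
\end{equation}

Take $A=\partial P$ and $W=\partial N$. By \eqref{eq:duality},
\[
\Sigma\Gamma(N,\partial N;\bc)\simeq H(P,\partial P;f^*\nu_N)
\simeq\Gamma(P;\nu_P^{-1}\wedge f^*\nu_N).
\]
So a point of the target of \eqref{eq:collapse} amounts to a map $\nu_P\to f^*\nu_N$.
We call it a \emph{stable normal invariant} if this map is an equivalence.
Equivalently, its Hurewicz image in $H_n(P,\partial P;f^*w)$ is a fundamental class,
where $w$ is the orientation system of $N$.

The following criterion is standard (cf.\ \cite{K2}, \cite{K4}).

\begin{lem}\label{lem:poincare}
The space $E(P,N)_f$ is the union of the components of $M_{\partial N}(\partial P)$
whose collapse is a stable normal invariant.
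\end{lem}

\begin{proof}
By definition, $E(P,N)_f$ consists of the $C\in M_{\partial N}(\partial P)$ for which
$(C,\partial P\amalg\partial N)$ is a Poincar\'e pair of dimension $n$. The class $[N]$
restricts to classes $[P]'$ and $[C]'$, and $[P]'$ is the Hurewicz image of the
collapse. Cap products with these classes map the exact sequence
\[
\cdots\to H^*(P,\partial P)\to H^*(N)\to H^*(C)\to\cdots
\]
to the exact sequence
\[
\cdots\to H_{n-*}(P)\to H_{n-*}(N,\partial N)\to
H_{n-*}(C,\partial P\amalg\partial N)\to\cdots,
\]
with coefficients in any local system on $N$. All local systems on $C$ arise from $N$.
So if $[P]'$ is a fundamental class, then $[C]'$ is one by the five lemma.

Conversely, suppose $C$ has a fundamental class. Since $\partial P\to P$ is
$2$-connected, $P$ has a fundamental class whose boundary matches it along
$\partial P$. The two glue to a class on $N$, which is fundamental by the five lemma.
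Uniqueness of fundamental classes shows that $[P]'$ is fundamental.
\end{proof}

\section{The tower of a pair of functors}\label{sec:pair}

In this section a \emph{pair} is any natural transformation $K\to M$ of tame functors.
Every construction will be functorial in the pair.

\subsection{Regrouping the layers}
Put
\[
\bK_j=\bD_jK,\qquad \bH_j=\cof(\bD_jK\to\bD_jM).
\]
Compose the map $\PP_{j-1}M\to\Oi\Sigma\bD_jM$ of Lemma \ref{lem:deloop} with the
projection to $\Oi\Sigma\bH_j$. Call the composite $\kappa$ and its fiber $\EE_j$. The
fiber of $\Sigma\bD_jM\to\Sigma\bH_j$ is $\Sigma\bK_j$, so we have fiber sequences
\begin{gather}
\EE_j\to\PP_{j-1}M\xrightarrow{\ \kappa\ }\Oi\Sigma\bH_j,\label{eq:kappa}\\
\PP_jM\to\EE_j\xrightarrow{\ o\ }\Oi\Sigma\bK_j.\label{eq:o}
\end{gather}
The result is a tower
\[
\cdots\to\PP_2M\to\EE_2\to\PP_1M\to\EE_1
\]
of functors of order $1$.

A superscript $K$ will denote the same construction for the pair $K\to K$, which maps
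to $K\to M$. Thus $\EE_j^K=\PP_{j-1}K$. In particular, $\EE_1^K=*$ gives $\EE_1$ a
basepoint and identifies it with $\Oi\bH_1$. Write $\alpha$ for the map from $M$, or
from any stage of the tower, to $\Oi\bH_1$.

\begin{lem}\label{lem:alpha}
If $F$ is $M$ or any stage of the tower, then the map
$\bar\alpha\colon\Si(F/F^K)\to\bH_1$ has order $2$.
\end{lem}

\begin{proof}
For $F=\EE_1$ this is the Freudenthal theorem. Otherwise $F\to\PP_1M$ and
$F^K\to\PP_1K$ have order $2$, so we may take $F=\PP_1M$. By the naturality of
\eqref{eq:o}, the sequence $\PP_1K\to\PP_1M\to\Oi\bH_1$ is a fiber sequence. Its Thom
map has order $2$ by Lemma \ref{lem:thom}. So does the projection
$(\PP_1M)_+\wedge\bH_1\to\bH_1$.
\end{proof}

\subsection{The pairing}
Fix $j\ge2$, and abbreviate $\EE_j\to\PP_{j-1}M\to\EE_{j-1}$ to
\[
Z\to X\to Y .
\]
For two of these functors $F\to F'$, put
\[
\langle F',F\rangle=\cof\big(\Si(F'^K/F^K)\to\Si(F'/F)\big).
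\]
There is a cofiber sequence
\begin{equation}\label{eq:triple}
\langle X,Z\rangle\to\langle Y,Z\rangle\to\langle Y,X\rangle .
\end{equation}

\begin{lem}\label{lem:ends}
The map $\kappa$ induces an equivalence $\PP_j\langle X,Z\rangle\simeq\Sigma\bH_j$. The
Thom map of $o$, followed by $\bar\alpha\wedge1$, induces an equivalence
$\PP_j\langle Y,X\rangle\simeq\bH_1\wedge\Sigma\bK_{j-1}$.
\end{lem}

\begin{proof}
Since $Z^K=X^K$, we have $\langle X,Z\rangle=\Si(X/Z)$. The Thom map
$\Si(X/Z)\to X_+\wedge\Sigma\bH_j$ has order $2j$ by Lemma \ref{lem:thom}. The
projection to $\Sigma\bH_j$ has order $j+1$. The first assertion follows from (F1).

The fibration $X^K\to Y^K$ is the pullback of $X\to Y$. Hence the Thom maps of $o$
induce
\[
\langle Y,X\rangle\to\Si(Y/Y^K)\wedge\Sigma\bK_{j-1}.
\]
The fiber of this map is $H(Y,Y^K;\Phi)$, where $\Phi_y=\fib(\theta_y)$. By Lemma
\ref{lem:thom} the coefficients $\Phi$ have order $2(j-1)$, and $Y^K\to Y$ has order
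$1$. So the map has order $2j-1\ge j+1$. By Lemma \ref{lem:alpha}, the map
$\bar\alpha\wedge1$ has order $2+(j-1)=j+1$. Its target is $j$-excisive by (F4). Apply
(F1) again.
\end{proof}

\begin{defn}
Applying $\PP_j$ to \eqref{eq:triple} gives a cofiber sequence
\[
\Sigma\bH_j\to\PP_j\langle Y,Z\rangle\to\bH_1\wedge\Sigma\bK_{j-1}.
\]
The \emph{pairing} of $K\to M$ is its connecting map
\[
b\colon\bH_1\wedge\bK_{j-1}\to\Sigma\bH_j .
\]
Thus $\PP_j\langle Y,Z\rangle=\cof(b)$.
\end{defn}

Evaluate everything at an object $A$. For $a\in\Oi\bH_1$, let
$b_a\colon\bK_{j-1}\to\Sigma\bH_j$ be the composite of $a\wedge-$ with $b$. Let
$\EE_{j,a}$ be the fiber of $\alpha\colon\EE_j\to\Oi\bH_1$ at $a$.

\begin{prop}\label{prop:principal}
There is a fiber sequence
\[
\EE_{j,a}\to\EE_{j-1,a}\xrightarrow{\ \ell\ }\Oi\cof(b_a),
\]
natural in the pair and in $a$.
\end{prop}

\begin{proof}
Write $Z_a\to X_a\to Y_a$ for the fibers at $a$. The cofiber sequence
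\[
\Si(X_a/Z_a)\to\Si(Y_a/Z_a)\to\Si(Y_a/X_a)
\]
maps to \eqref{eq:triple}, and hence to
\[
\Sigma\bH_j\to\cof(b)\to\bH_1\wedge\Sigma\bK_{j-1}.
\]
By Lemma \ref{lem:ends}, the first component is $\bar\kappa$. Since $\alpha$ is constant
on $Y_a$, the third component is $\bar o$ followed by $a\wedge-$. The map therefore
lifts to the pullback of the last sequence along $a\wedge-$, which is
\[
\Sigma\bH_j\to\cof(b_a)\to\Sigma\bK_{j-1}.
\]
Taking adjoints, we get a commutative diagram
\[
\xymatrix{
Z_a\ar[r]\ar[d] & {*}\ar[d] & \\
X_a\ar[r]^-{\kappa}\ar[d] & \Oi\Sigma\bH_j\ar[r]\ar[d] & {*}\ar[d]\\
Y_a\ar[r]^-{\ell} & \Oi\cof(b_a)\ar[r] & \Oi\Sigma\bK_{j-1}.
}
\]
The upper square is cartesian by \eqref{eq:kappa}, and the lower rectangle is cartesian
by \eqref{eq:o}. The right square is cartesian as well. Hence so is the lower left
square, and therefore so is the left rectangle.
\end{proof}

\section{Proof of Proposition \ref{prop:cyclic}}\label{sec:coeff}

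Consider the \emph{diagonal pair} $U\to U\times U$ of functors of a based space $U$.
Here $\bK_j=\bL_j(\Si U)$, and the inclusion of the second factor identifies $\bH_j$
with $\bL_j(\Si U)$. Its pairing is a map
\[
\Si U\wedge\bL_{j-1}(\Si U)\to\Sigma\bL_j(\Si U).
\]
By (F3), this comes from an equivariant map
$\beta_j\colon\Ind_{\Sigma_{j-1}}^{\Sigma_j}\cW_{j-1}\to\Sigma\cW_j$, which is the map
announced in the introduction. For any spectrum $V$, it gives a natural fiber sequence
\begin{equation}\label{eq:beta}
\bC_j(V):=(\cC_j\wedge V^{\wedge j})_{h\Sigma_j}\to
V\wedge\bL_{j-1}(V)\xrightarrow{\ \beta\ }\Sigma\bL_j(V).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:cyclic}]
Let $U$ be a wedge of $j$ copies of $S^p$, with $p\ge3$ odd, and let
$\iota_1,\dots,\iota_j$ be the inclusions. Call a higher homotopy class of $F(U)$
\emph{multilinear} if it is killed by collapsing any one of the spheres. These classes
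form a natural direct summand, namely the homotopy of the $j$-th cross effect of $F$.
This summand vanishes if $F$ is $(j-1)$-excisive.

By the Hilton--Milnor theorem, the multilinear part of $\pi_{j(p-1)+1}U$ is $\Lie(j)$,
spanned by iterated Whitehead products of the $\iota_i$. The map
$U\to\PP_j(\mathrm{id})(U)$ is $((j+1)(p-1)+1)$-connected, so this group is also the
multilinear part of $\pi_{j(p-1)+1}\bL_j$. As $p$ is odd, we obtain
\[
\Lie(j)\cong\pi_{1-j}\cW_j\otimes\sgn .
\]
We claim that under these isomorphisms $\pi_{2-j}\beta_j$ is the map \eqref{eq:bracket},
up to a sign that depends only on $j$ and $p$.

Let $v\in\pi_qU$, with $q=(j-1)(p-1)+1$, be an iterated Whitehead product of the classes
other than $\iota_i$, each used once. It determines a class $\bar v\in\pi_q\bK_{j-1}$.
Let $\xi$ and $\eta$ be the images in $\pi_*Z$ of the classes $(0,\iota_i)$ and $(v,v)$
of $\pi_*(U\times U)$. Then $\eta$ lies in $Z^K=X^K$. There it is obtained by letting
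$\bar v$ act on the basepoint of the principal fibration $X\to Y$. Letting $\bar v$ act
on $\xi$ gives the middle arrow of a commutative diagram
\[
\xymatrix{
S^p\vee S^q\ar[r]\ar[d]_{\xi\vee\eta} & S^p\times S^q\ar[r]\ar[d]^g & S^p\ar[d]\\
Z\ar[r] & X\ar[r] & Y,
}
\]
in which the subdiagram $S^q\to S^q\to*$ of the top row maps to $Z^K\to X^K\to Y^K$.

The analogue of \eqref{eq:triple} for the top row is $S^{p+q}\to0\to S^{p+q+1}$. The
Thom map, followed by $\bar\alpha\wedge1$, carries the last sphere to
$\pm\iota_i\wedge\bar v$. Hence $\pm b(\iota_i\wedge\bar v)$ is the class that
$\kappa\circ g$ defines on the top cell of $S^p\times S^q$. The boundary map
\[
\partial\colon\pi_{p+q}\Sigma\bH_j\to\pi_{p+q-1}Z
\]
of \eqref{eq:kappa} sends this class to the image of the attaching map of that cell,
which is $[\xi,\eta]$.

Now $[\xi,\eta]$ is the image of $(0,[\iota_i,v])$, so it is also $\pm\partial$ of the
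class of $[\iota_i,v]$ in $\pi_*\bH_j$. Both classes are multilinear. Since $X$ is
$(j-1)$-excisive, $\partial$ is injective on multilinear classes. Therefore
$b(\iota_i\wedge\bar v)=\pm[\iota_i,v]$, which proves the claim.

The source of $\beta_j$ is a wedge of $j\,(j-2)!$ copies of $S^{2-j}$, and its target is
a wedge of $(j-1)!$ copies. By the claim, $\beta_j$ is surjective on $\pi_{2-j}$, so it
splits non-equivariantly. Its fiber is thus a wedge of $j\,(j-2)!-(j-1)!=(j-2)!$
spheres, and the claim identifies $\pi_{2-j}\cC_j$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

Fix $f\colon P\to N$. For a finite space $W$ over $N$, we apply \S\ref{sec:pair} to the
pair
\[
K=M_N\to M_W
\]
induced by $W\to N$. These functors are tame by Proposition \ref{prop:analytic}.

\subsection{The layers}
For $A\in\cA_*$, the basepoint of $M_\emptyset(A)$ is
\[
C_A=A\cup_PN .
\]
It has a section over $N$, and its fiberwise suspension spectrum is $\bc$. There is also
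a natural section $\sigma\colon M_\emptyset\to M_P$, given by the composite
$P\to A\to C$.

\begin{lem}\label{lem:layers}
There are equivalences of functors on $\cA$
\[
\bH_j\simeq\Sigma\Gamma(N,W;\bL_j\bc),\qquad \bK_j\simeq\Gamma(P;f^*\bL_j\bc),
\]
the first of which is natural in $W$. For $j=1$, the first identifies $\alpha$ with the
collapse \eqref{eq:collapse}.
\end{lem}

\begin{proof}
All four functors are $j$-homogeneous, so by (F2) we may work on $\cA_*$. There we have
a fiber sequence $\map_N(W,C_A)\to M_W(A)\to M_\emptyset(A)$. Its first term is a finite
limit of fibers of $C_A\to N$. Applying $\bD_j$ gives a cofiber sequence
\begin{equation}\label{eq:DM}
\Gamma(W;\bL_j\bc)\to\bD_jM_W\to\bD_jM_\emptyset,
\end{equation}
natural in $W$. Comparing $W$ with $N$ gives the formula for $\bH_j$.

The next step is a form of the Browder construction \cite[thm.~B]{K4}. Consider the
pullback of
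\[
M_N\to M_P\xleftarrow{\ \sigma\ }M_\emptyset .
\]
One of its points is a $C\in M_\emptyset(A)$ together with a map $C_A\to C$ under $A$
and over $N$. Such a map becomes an equivalence after gluing in $P$, so it is a homology
isomorphism for all local systems on $N$. If $A$ has level $2$, then both spaces are
$2$-connected over $N$, and the map is an equivalence. So the pullback is contractible
on objects of level $2$, and its layers vanish. It follows that
\begin{equation}\label{eq:Kj}
\bK_j\xrightarrow{\ \simeq\ }\cof(\bD_j\sigma)\xleftarrow{\ \simeq\ }\Gamma(P;\bL_j\bc),
\end{equation}
where the second map is an equivalence because $\sigma$ splits \eqref{eq:DM} for $W=P$.

The collapse is natural in $W$, and its target is trivial for $W=N$. Hence it induces a
map $\Si(M_W/K)\to\Sigma\Gamma(N,W;\bc)$. The target is linear, so by Lemma
\ref{lem:alpha} this factors uniquely through $\bar\alpha$. The resulting map out of
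$\bH_1$ can be computed on the pair $\map_N(N,C_A)\to\map_N(W,C_A)$, which has the same
$\bH_1$. On that pair, both $\alpha$ and the collapse are given by stabilization
followed by the boundary map $\Gamma(W;\bc)\to\Sigma\Gamma(N,W;\bc)$.
\end{proof}

\subsection{The pairing}
For a spectrum $\cE$ over $N$, evaluation of sections gives a map
\[
\bc\wedge\Gamma(P;f^*\cE)=f_!\big(\be\wedge\Gamma(P;f^*\cE)\big)\to
f_!(\be\wedge f^*\cE)=\bc\wedge\cE .
\]
Take $\cE=\bL_{j-1}\bc$ and apply $\Sigma\Gamma(N,W;-)$. By Lemma \ref{lem:layers}, the
result is a map
\[
\mu\colon\bH_1\wedge\bK_{j-1}\to\Sigma\Gamma(N,W;\bc\wedge\bL_{j-1}\bc).
\]
The map $\beta$ of \eqref{eq:beta}, applied fiberwise, induces
\[
\beta_*\colon\Sigma\Gamma(N,W;\bc\wedge\bL_{j-1}\bc)\to\Sigma\bH_j .
\]

\begin{prop}\label{prop:b}
The pairing $b$ of $M_N\to M_W$ is homotopic to $\beta_*\circ\mu$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to a point of $N$.} For a spectrum $\cE$ over $N$, put
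$\Psi_\cE(W)=\Sigma\Gamma(N,W;\cE)$. We claim that every natural transformation
$\Psi_\cE\to\Psi_{\cE'}$ is induced by a unique map $\cE\to\cE'$. Indeed, $\Psi_\cE$ and
$\Gamma(-;\cE)$ determine each other functorially, by the formulas
\begin{align*}
\Gamma(W;\cE)&=\Sigma^{-1}\cof\big(\Psi_\cE(W)\to\Psi_\cE(\emptyset)\big),\\
\Psi_\cE(W)&=\cof\big(\Gamma(N;\cE)\to\Gamma(W;\cE)\big).
\end{align*}
The functor $\Gamma(-;\cE)$ turns finite colimits into limits, and the finite spaces over
$N$ are freely generated under finite colimits by the points of $N$. This proves the
claim. The fiber at $y$ of the map $\cE\to\cE'$ is the value of the transformation at
$W=N\amalg y$.

The pairing is natural in $W$. It is therefore induced by a map
\[
b'\colon\bc\wedge\bK_{j-1}\to\Sigma\bL_j\bc
\]
of spectra over $N$, where $b'_y$ is the pairing of $M_N\to M_{N\amalg y}$.

\emph{Step 2: reduction to a point of $P$.} Since $\bc=f_!\be$, the map $b'$ is determined
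by its adjoint over $P$. For $x\in P$ put $y=f(x)$, and let $\iota_x\colon\be_x\to\bc_y$
be the unit. We must give a homotopy, natural in $x$,
\begin{equation}\label{eq:goal}
b'_y\circ(\iota_x\wedge1)\simeq\beta\circ(\iota_x\wedge\mathrm{ev}_x)\colon
\be_x\wedge\bK_{j-1}\to\Sigma\bL_j\bc_y .
\end{equation}
The source and target are $j$-homogeneous, so by (F2) we may work on $\cA_*$.

\emph{Step 3: comparison of pairs.} Restriction along $y\to N$ is a map from the pair
$M_N\to M_{N\amalg y}$ to the pair $M_y\to M_{y\amalg y}$ induced by the fold map. By
\eqref{eq:DM}, it is an equivalence on each $\bH_i$. So $b'_y$ factors through the pairing
\[
b''\colon\bc_y\wedge\bD_{j-1}M_y\to\Sigma\bL_j\bc_y
\]
of the second pair. Evaluating $\sigma$ at $x$ gives a section
$\sigma_x\colon M_\emptyset\to M_y$, and hence a splitting
\[
\bD_{j-1}M_y\simeq\bL_{j-1}\bc_y\vee\bD_{j-1}M_\emptyset .
\]
By the definition \eqref{eq:Kj}, the component of $\bK_{j-1}\to\bD_{j-1}M_y$ in the first
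summand is $\mathrm{ev}_x$. We now compute $b''\circ(\iota_x\wedge1)$ on each summand.

The fiber of $M_y\to M_{y\amalg y}$ over the basepoint of $M_\emptyset$ is the diagonal
pair of the based space $(C_A)_y$. Its inclusion is an equivalence on each $\bH_i$, and on
$\bK_{j-1}$ it is the inclusion of the first summand. Thus $b''$ restricts to $\beta$ on
the first summand.

For the second summand, let $A_x$ be the fiber of $A$ at $x$. It is a based space with
suspension spectrum $\be_x$, and it maps to $C_y$ for every $C\in M_\emptyset(A)$. This
gives maps of pairs, written vertically,
\[
\xymatrix{
{*}\ar[d] & M_\emptyset\ar[l]\ar[r]^{\sigma_x}\ar[d] & M_y\ar[d]\\
A_x & M_\emptyset\times A_x\ar[l]\ar[r] & M_{y\amalg y}.
}
\]
The lower right map sends $(C,z)$ to $C$ with the two points $\sigma_x(C)$ and $z$. The
left map of pairs is an equivalence on $\bH_j$, and its target has $\bK_{j-1}=0$. So the
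pairing of the middle pair is canonically null. The right map of pairs induces $\iota_x$
on $\bH_1$, and the inclusion of the second summand on $\bK_{j-1}$. Thus
$b''\circ(\iota_x\wedge1)$ is canonically null on the second summand.

All of these maps of pairs are natural in $x$. Together they give \eqref{eq:goal}.
\end{proof}

\subsection{The spaces $E_j(P,N)$}
From now on $W=\partial N$, and all functors are evaluated at $A=\partial P$. This object
has level $m=n-k-1\ge2$, so $\bc$ is $m$-connective.

\begin{defn}
The space $E_j(P,N)_f$ is the union of the components of $\EE_j$ that $\alpha$ maps to
stable normal invariants. The construction is functorial in $f$, and so these spaces are
the fibers of a space $E_j(P,N)$ over $\map(P,N)$.
\end{defn}

By Lemmas \ref{lem:poincare} and \ref{lem:layers}, $E(P,N)_f$ is the preimage of
$E_j(P,N)_f$ under $M_{\partial N}\to\EE_j$. This defines $\phi_j$.

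\begin{proof}[Proof of Theorem \ref{thm:A}]
\emph{The layers.} Let $a$ be a stable normal invariant and put $\cE=\bL_{j-1}\bc$. Under
duality for $N$, the map $\mu_a=\mu\circ(a\wedge-)$ becomes the map
\[
\Gamma(P;f^*\cE)\to H(P,\partial P;f^*\nu_N\wedge f^*\cE)
\]
given by cap product with $a\in\Oi H(P,\partial P;f^*\nu_N)$. The class $a$ is the image
of $[P]$ under an equivalence $\nu_P\simeq f^*\nu_N$. So $\mu_a$ is an equivalence, by
duality for $P$.

Proposition \ref{prop:b} and \eqref{eq:beta} now give an equivalence, natural in $a$,
\begin{equation}\label{eq:cof}
\cof(b_a)\simeq\cof(\beta_*)=\Sigma\Lambda,\qquad
\Lambda:=\Sigma\Gamma(N,\partial N;\bC_j\bc).
\end{equation}
The spectrum $\Lambda$ does not depend on $a$. The sequences of Proposition
\ref{prop:principal} therefore assemble to a fiber sequence
\[
E_j(P,N)_f\to E_{j-1}(P,N)_f\to\Oi\Sigma\Lambda .
\]

It remains to identify $\Lambda$ with $\Lambda_j(f)$. Let $\Omega(x,y)$ be the space of
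paths from $f(x)$ to $y$. Duality for $P$ gives
\[
\bc_y=\Sigma^{-1}H(P,\partial P;\Si_+\Omega(-,y))\simeq
\Gamma(P;\tau_P\wedge\Omega(-,y)_+).
\]
Since $P$ is finite, $\bc_y^{\wedge j}$ is the spectrum of sections over $P^{\times j}$ of
the $j$-fold external smash power of these coefficients, compatibly with the action of
$\Sigma_j$. Duality for $N$ gives
$\Sigma\Gamma(N,\partial N;-)\simeq\colim_N(\tau_N^{-1}\wedge-)$. This colimit commutes
with homotopy orbits and with $\Gamma(P^{\times j};-)$. Hence $\Lambda\simeq\Lambda_j(f)$.

\emph{Convergence.} By Proposition \ref{prop:cyclic}, $\bC_j\bc$ is $(2-j+jm)$-connective.
So $\Lambda_j(f)$ is $c_j$-connective, where
\[
c_j=3-n+j(n-k-2).
\]
It follows that $E_j(P,N)\to E_{j-1}(P,N)$ is $c_j$-connected. The $c_j$ increase, so
$E_i(P,N)\to E_j(P,N)$ is $c_{j+1}$-connected for every $i>j$.

Now consider the maps $M_{\partial N}\to\PP_iM_{\partial N}\to\EE_i$. The connectivity of
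the first tends to infinity with $i$, by Proposition \ref{prop:analytic}. So does that of
the second, by \eqref{eq:o}, because $\bK_i=\Gamma(P;\bL_i\bc)$ is
$(i(m-1)+1-\dim P)$-connective. Here $\dim P$ is the dimension of a finite complex
equivalent to $P$. Taking $i$ large shows that $\phi_j$ is $c_{j+1}$-connected.

\emph{The first stage.} By definition, $E_1(P,N)_f$ is the space of stable normal
invariants, that is, of equivalences $\nu_P\simeq f^*\nu_N$. The map
$E(P,N)\to E(P\times D^1,N\times D^1)$ replaces $\partial P$ by its unreduced fiberwise
suspension over $P$. It replaces $\partial N$ and $C$ by their unreduced fiberwise
suspensions over $N$. This suspends each of $S_{P,\partial P}$, $S_{N,\partial N}$ and
$S_{N,C}$. The collapse maps are therefore compatible with equivalences
\[
E_1(P,N)\simeq E_1(P\times D^1,N\times D^1)\simeq\cdots .
\]
The space $P\times D^i$ has homotopy codimension $\ge n+i-k$, so its map $\phi_1$ is
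$(n+i-2k-1)$-connected. Passing to the colimit gives $I(P,N)\simeq E_1(P,N)$.
\end{proof}

\section{Proof of Theorems \ref{thm:B} and \ref{thm:C}}\label{sec:BC}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $N=D^n$. The sectioning makes $\partial P$ an object of $\cA_*$, with
$C_{\partial P}=P^\xi$. On $\cA_*$ there is a map of pairs
\[
(*\to\Omega^{n-1}C_A)\longrightarrow(M_{D^n}\to M_{S^{n-1}}),
\]
which sends $g\colon S^{n-1}\to C_A$ to the point $(C_A,g)$. On normal invariants at
$A=\partial P$ this is the Browder construction, which \cite[thm.~B]{K4} identifies with
the forgetful map.

The first pair has $\bK_j=0$, so its $j$-th stage is $\Omega^{n-1}\PP_j(\mathrm{id})(C_A)$.
We thus obtain the required map of towers. By \eqref{eq:DM}, the map of pairs is an
equivalence on each $\bH_j$. For $j=1$ this gives the equivalence of first stages.

Let $j\ge2$. For the first pair, $\cof(b_a)=\Sigma\bH_j$. By the naturality of Proposition
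\ref{prop:principal} and by \eqref{eq:cof}, the map of layers is the desuspension of the
canonical map $\Sigma\bH_j\to\cof(\beta_*)$. This is induced by $\cW_j\to\cC_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Put $P=\coprod_iQ_i$ and $c=3-n+\sum_i(n-q_i-2)$. Fix $f\colon P\to N$. For each $S$, let
$M_W^S$ be the functor on $\cA$ obtained by restricting $A$ to $Q_S$ and applying the
moduli functor of $f|Q_S$. Gluing $Q_{S\setminus T}$ into the complement defines
$M_W^S\to M_W^T$ for $T\subset S$. This gives a cube of pairs, and hence a cube of towers
$E_j(Q_S,N)$.

We have $E_1(Q_S,N)=\prod_{i\in S}E_1(Q_i,N)$, so the cube of first stages is cartesian. It
therefore suffices to fix $(f,a)\in E_1(P,N)$ and to show that the cube of fibers of
$E(Q_S,N)\to E_1(Q_S,N)$ is $c$-cartesian. By the convergence in Theorem \ref{thm:A}, it is
enough to show that $S\mapsto\EE^S_{j,a}$ is $c$-cartesian for every $j$.

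For $j=1$ this is a cube of points. For $j\ge2$, Proposition \ref{prop:principal} gives a
fiber sequence of cubes
\[
\EE^S_{j,a}\to\EE^S_{j-1,a}\to\Oi\cof(b_a^S).
\]
By induction on $j$, it remains to prove that the total fiber of $S\mapsto\cof(b_a^S)$ is
$(c+1)$-connective.

We have $\bc=\bigvee_i\bc_i$, where $\bc_i$ comes from $Q_i$ and is $(n-q_i-1)$-connective.
Each of the spectra
\[
\bK_{j-1}=\prod_i\Gamma(Q_i;\bL_{j-1}\bc),\qquad
\Sigma\Gamma(N,\partial N;\bc\wedge\bL_{j-1}\bc),\qquad \bH_j
\]
splits according to the set of indices that occur. In the first of them, the index of $Q_i$
counts as occurring. The equivalences of Lemma \ref{lem:layers} are natural in $S$, since
\eqref{eq:DM} and $\sigma$ are. So the cubes $\bK_{j-1}^S$ and $\bH_j^S$ consist of
projections, and their total fibers are the summands in which every index occurs.

The map between these total fibers is the corresponding component of
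$b_a\simeq\beta_*\mu_a$. Both $\mu_a$ and $\beta_*$ respect the splittings, and $\mu_a$ is an
equivalence. Hence the total fiber of $S\mapsto\cof(b_a^S)$ is the summand of
\[
\Sigma^2\Gamma(N,\partial N;\bC_j\bc)
\]
in which every index occurs. This is zero for $j<s$.

For $j\ge s$, the spectrum $\cC_j\wedge\bc_{i_1}\wedge\dots\wedge\bc_{i_j}$ is
$(2+\sum_l(n-q_{i_l}-2))$-connective, by Proposition \ref{prop:cyclic}. When every index
occurs, this number is at least $2+\sum_i(n-q_i-2)$. Homotopy orbits preserve connectivity,
and $\Sigma^2\Gamma(N,\partial N;-)$ lowers it by at most $n-2$. So the total fiber is
$(c+1)$-connective, as required.
\end{proof}

\end{document}
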